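# Two-bridge knots freely generate a retract of the equivariant concordance group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Di Prisa and Framba proved that a directed strongly invertible knot has infinite order in the equivariant concordance group if its butterfly link has nonzero Conway polynomial. They deduced that every 2-bridge knot has infinite order. We determine all relations among directed 2-bridge knots: the only ones are $KK^{-1}=1$. The free group they generate is a retract of the equivariant concordance group. In particular this proves the conjecture of Alfieri and Boyle that the group has a nonabelian free subgroup. We also weaken the hypothesis and strengthen the conclusion of the Conway polynomial criterion.

## 1. Introduction

We work in the smooth category. A *directed knot* is a strongly invertible knot $(K,\rho)$ together with an oriented half-axis $h$. Two directed knots are *equivalent* if an orientation-preserving diffeomorphism of $S^3$ matches these data. Their equivariant concordance classes form Sakuma's group $\widetilde{\mathcal C}$ under equivariant connected sum $\widetilde\#$ [S]. The inverse $K^{-1}$ is the mirror image with $h$ reversed.

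The *butterfly link* [BI] is the 2-component link with linking number zero obtained from $K$ by a band move along $h$. With the orientation inherited from $K$ it is written $\widehat{L_b}(K)$. A *directed 2-bridge knot* is a nontrivial 2-bridge knot with any strong inversion and any direction.

**Previous results.**

- Di Prisa and Framba [DF1] proved that $\nabla_{\widehat{L_b}(K)}/(z\nabla_K)$ defines an additive homomorphism on $\widetilde{\mathcal C}$. Hence $K$ has infinite order if $\nabla_{\widehat{L_b}(K)}\ne0$. They deduced that every directed 2-bridge knot has infinite order.
- Homomorphisms to abelian groups give independence results for particular infinite families [MP, D2, DS, I].
- The group $\widetilde{\mathcal C}$ is not abelian [D1] and not solvable [DF2].

Alfieri and Boyle [AB] conjectured that $\widetilde{\mathcal C}$ contains a nonabelian free group; see also the introduction of [DF2]. To my knowledge this has remained open.

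**New results.** No directed 2-bridge knot is equivalent to its inverse (Lemma 9). Let $\mathcal S$ contain one member of each pair $\{K,K^{-1}\}$ of equivalence classes of directed 2-bridge knots.

**Theorem A.** *There is a surjective homomorphism $\Phi:\widetilde{\mathcal C}\to F*H$, where $H$ is torsion-free and $F$ is the free group on $\mathcal S$, such that $\Phi(s)=s$ for all $s\in\mathcal S$.*

**Corollary B.**

1. *A sum $K_1\widetilde\#\cdots\widetilde\#K_m$ of directed 2-bridge knots is equivariantly slice if and only if the word $K_1\cdots K_m$ can be emptied by repeatedly deleting adjacent inverse pairs. In particular, equivariantly concordant directed 2-bridge knots are equivalent.*
2. *The set $\mathcal S$ freely generates a retract of $\widetilde{\mathcal C}$. Thus $\widetilde{\mathcal C}$ contains a free group of infinite rank, and every countable group is a quotient of $\widetilde{\mathcal C}$.*
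3. *The set $\mathcal S$ is a basis of a direct summand $\mathbb Z^\infty$ of the abelianization of $\widetilde{\mathcal C}$.*

**Theorem C.** *If $\nabla_{\widehat{L_b}(K)}\neq0$, then $\Phi(K)\ne1$. If $\Phi(K)\neq1$, then $K$ together with all but finitely many members of $\mathcal S$ is a basis of a free subgroup of $\widetilde{\mathcal C}$.*

Theorem C contains the main theorem of [DF1]. The hypothesis $\Phi(K)\ne1$ is strictly weaker than theirs. Indeed, the commutator of two distinct members of $\mathcal S$ satisfies it, while its butterfly link has zero Conway polynomial by additivity.

**Method and credits.** The map $\Phi$ is an Artin representation of a graph in the double branched cover of $K$. Artin representations of string links appear in [HL] and were applied to $\widetilde{\mathcal C}$ in [DF2]. As in [KLW, Sk], the Jacobian of the representation is a quotient of two torsions.

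Counting prime factors of commutative torsions gives abelian quotients, as in [CFK]. We instead evaluate the torsions on generic matrices, in the spirit of [HKV]. The group then moves the prime factors, and the key point (Proposition 3) is that suitable factors have trivial stabilizer. Counting them gives cocycles that behave like Fox derivatives. A similar use of divisors for birational groups appears in [CC].

## 2. A rigidity property of determinants

Fix $n\ge2$; later $n=5$. Let $R=\mathbb C\langle\langle X_1,\dots,X_n\rangle\rangle$, and write $O(d)$ for terms of degree at least $d$. Let $\mathfrak L\subset R$ be the free Lie algebra over $\mathbb Q$ on the $X_j$, with completion $\widehat{\mathfrak L}$. Put
$$G=\exp\widehat{\mathfrak L},\qquad x_j=e^{X_j}\ \ (1\le j\le n),\qquad x_0=(x_1\cdots x_n)^{-1},\qquad X_0=-\sum_{j=1}^nX_j .$$
Then $G$ is the Malcev completion of the free group on $x_1,\dots,x_n$.

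Let $\mathcal A$ be the group of continuous algebra automorphisms of $R$ that send each of $x_0,\dots,x_n$ to a $G$-conjugate of itself. They preserve $G$ and fix linear terms. Let $\mathcal O$ be the quotient of $\mathcal A$ by the conjugations by elements of $G$.

Every $g\ne1$ in $\mathcal A$ has a *leading term*. This is the nonzero derivation $D$ of $\mathfrak L$, raising degrees by some $k\ge1$, such that $gX_j=X_j+DX_j+O(k+2)$.

**Lemma 1.** *Every nontrivial element of $\mathcal O$ has a representative whose leading term is not an inner derivation. The group $\mathcal O$ is torsion-free.*

*Proof.* If the leading term is $\operatorname{ad}w$, compose with conjugation by $e^{-w}$. This raises $k$ or gives the identity. If the process never reaches a non-inner leading term, the product of the conjugating elements converges, and $g$ is a conjugation.

A nontrivial conjugation has inner leading term, and $g^m$ has leading term $mD$. This gives the second claim. ∎

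Let $\Lambda_N$ be the ring of commutative formal power series over $\mathbb C$ in the entries of $n$ generic $N\times N$ matrices. It is a unique factorization domain. For a square matrix $J$ over $R$, substitute the generic matrices for the $X_j$ and take the determinant; call the result $\det_NJ\in\Lambda_N$. The group $\mathcal A$ acts on $\Lambda_N$ by substitution, and $\det_N$ is equivariant.

**Lemma 2.** *Let $g\in\mathcal A$ have leading term $D$ of degree $k$. Let $f=\ell+O(2)\in R$, with $\ell\neq0$ linear. Suppose that $\det_Nf$ divides $\det_N(gf)$ for infinitely many $N$. Then $D\ell=[\ell,m]$ for some $m\in\mathfrak L\otimes\mathbb C$ of degree $k$.*

*Proof.* Put $\eta=D\ell$. Since $gf=f+\eta+O(k+2)$,
$${\det}_N(gf)-{\det}_Nf=\operatorname{tr}(\operatorname{adj}(\ell)\,\eta)+O(N+k+1).$$
Comparing lowest terms, $\det\ell$ divides $\operatorname{tr}(\operatorname{adj}(\ell)\eta)$ for the given values of $N$.

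Complete $\ell$ to a basis $\ell,Y_2,\dots,Y_n$ of the linear forms. Write $\eta$ as $\sum Y_i\eta_{ij}Y_j$ plus words that begin or end with $\ell$. Substitute
$$\ell=\begin{pmatrix}\ell'&0\\0&0\end{pmatrix},\qquad Y_i=\begin{pmatrix}Y_i'&tb_i\\ta_i&0\end{pmatrix},$$
with $\ell'$ invertible of size $N-1$. The trace vanishes, and it equals $\det\ell'$ times the lower right entry of $\eta$. The coefficient of $t^2$ in that entry is $\sum a_i\eta_{ij}(\ell',Y')b_j$. The rows $a_i$ and columns $b_j$ are arbitrary, so each $\eta_{ij}$ vanishes on all matrices of size $N-1$. As $N$ can be arbitrarily large, $\eta_{ij}=0$.

The element $\eta$ is a Lie polynomial of degree at least 2. Hence it contains no pure power of $\ell$, and it is unchanged when a scalar is added to $\ell$. For fixed $(i_1,\dots,i_d)$, encode the word $\ell^{r_0}Y_{i_1}\ell^{r_1}\cdots Y_{i_d}\ell^{r_d}$ by the monomial $t_0^{r_0}\cdots t_d^{r_d}$. The corresponding part of $\eta$ becomes a polynomial that vanishes on $t_0=t_d=0$ and is invariant under simultaneous translation of all the $t_i$. It is therefore divisible by $t_0-t_d$.

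Multiplication by $t_0-t_d$ encodes $[\ell,\cdot\,]$, so $\eta=[\ell,m']$ for some associative polynomial $m'$. The Poincaré–Birkhoff–Witt symmetrization gives a graded, ad-equivariant projection from the free associative algebra onto $\mathfrak L\otimes\mathbb C$. Let $m$ be the image of $m'$. ∎

A linear form can be written $\ell=\sum_{j=0}^nc_jX_j$, uniquely up to adding one constant to all the $c_j$. Call $\ell$ *generic* if the $c_j$ are distinct and there are indices $a\ne b$ such that
$$\kappa_{ij}=\frac{(c_i-c_b)(c_j-c_a)}{(c_i-c_a)(c_j-c_b)}\notin\mathbb Q\qquad\text{for all distinct }i,j\notin\{a,b\}.\tag{1}$$

**Proposition 3.** *Let $f=\ell+O(2)$ with $\ell$ generic, and let $g\in\mathcal A$. If $\det_N(gf)$ and $\det_Nf$ are associates for infinitely many $N$, then $g$ is trivial in $\mathcal O$.*

*Proof.* Suppose not. Conjugations do not change $\det_N$, so by Lemma 1 we may assume that the leading term $D$ is not inner. Apply Lemma 2 to $f$ and to each $x_j-1$. This gives Lie polynomials of degree $k$ with
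$$D\ell=[\ell,m],\qquad DX_j=[X_j,u_j]\quad(0\le j\le n).$$
The $u_j$ solve rational linear equations, so they can be chosen rational.

We show that $D$ is inner, which is a contradiction. The equations are symmetric in the indices $0,\dots,n$, so assume $(a,b)=(0,1)$ and $c_0=0$. After changing $D$ by an inner derivation, assume also $u_0=0$.

Then $\sum_{j\ge1}[X_j,u_j]=0$. So $\Psi=\sum_{j\geq1} X_ju_j=\sum_{j\geq1} u_jX_j$ is invariant under cyclic rotation of words. Use subscripts for coefficients of words in $X_1,\dots,X_n$. Comparing the coefficients of $X_iwX_j$ in $D\ell=[\ell,m]$ gives
$$(c_i-c_j)\Psi_{iwj}=c_im_{wj}-c_jm_{iw}.\tag{2}$$

*Case $k\geq2$.* Taking $i=j$ in (2), and using $c_i\ne0$, shows that $m$ is cyclically invariant. But $m$ is a sum of commutators, so its average over cyclic rotations is zero. Thus $m=0$. By (2), $\Psi$ contains no word whose first and last letters differ. By cyclic invariance it contains only powers of single letters. Hence $u_j\in\mathbb QX_j^k$ and $D=0$.

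*Case $k=1$.* Here $(\Psi_{ij})$ is a rational symmetric matrix. Put $z_i=1/c_i$. Then (2) reads $(z_j-z_i)\Psi_{ij}=z_jm_j-z_im_i$. Summing around the triangle $1,i,j$, for distinct $i,j\ge2$, gives
$$(z_i-z_1)(\Psi_{1i}-\Psi_{ij})=(z_j-z_1)(\Psi_{1j}-\Psi_{ij}).$$
Since $(z_i-z_1)/(z_j-z_1)=\kappa_{ij}\notin\mathbb Q$, we get $\Psi_{1i}=\Psi_{ij}=\Psi_{1j}$. So all off-diagonal entries have a common value $\psi$. Then $DX_j=[X_j,\psi(X_1+\dots+X_n)]$ for all $j$, and $D$ is inner. ∎

## 3. Cocycles and free factors

Let $\Xi=\{\xi\in\mathbb C^{n+1}:\sum\xi_j=0\}$, and regard $X_j$ as the coordinate $\xi_j$. For $\gamma\in G$, let $\xi(\gamma)$ be the value at $\xi$ of the linear term of $\gamma$.

Let $J$ be a square matrix over $\mathbb ZG$. Replacing each $\gamma$ by $e^{\xi(\gamma)}\gamma$ gives a matrix $J(\xi)$ over $R$. Let $\Delta_J(\xi)$ be the determinant of its constant term. This is an entire function on $\Xi$, and $\det_1J(\xi)$ is its Taylor series at $\xi$. Call $J$ *regular* if $\Delta_J(0)\ne0$.

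**Lemma 4.** *If $\det_NJ(0)=\det_NJ'(0)$, then $\det_NJ(\xi)=\det_NJ'(\xi)$ for all $\xi$.*

*Proof.* First treat $\xi_1,\dots,\xi_n$ as central formal variables. Since $\log\gamma$ is a Lie series, the substitution $X_j\mapsto X_j+\xi_j$ multiplies $\gamma\in G$ by $e^{\xi(\gamma)}$. So the identity holds as a formal power series in $\xi$. On both sides, the coefficient of each monomial of $\Lambda_N$ is an entire function of $\xi$. Hence the identity holds everywhere. ∎

Put $y_j=x_j-1$. The augmentation ideal of $R$ is a free left module on $y_1,\dots,y_n$. For $g\in\mathcal A$, define the Jacobian $E(g)$ by $gy_j=\sum_lE(g)_{jl}\,y_l$. Then $E(gg')=g(E(g'))E(g)$.

A *torsion pair* for $g$ is a pair $(J^0,J^1)$ of regular matrices such that
$${\det}_NJ^1(0)={\det}_NE(g)\cdot{\det}_NJ^0(0)\qquad\text{for all }N.$$
We need two facts about torsion pairs.

**(a)** If $(J^\epsilon)$ and $(J'^\epsilon)$ are torsion pairs for $g$ and $g'$, then $(J^\epsilon\oplus gJ'^\epsilon)_{\epsilon=0,1}$ is one for $gg'$. This is the chain rule above.

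**(b)** Conjugation by $u\in G$ has the torsion pair $(1,u^{n-1})$. To see this, write $u-1=\sum u_ly_l$. From $uy_ju^{-1}=uy_j-uy_ju^{-1}(u-1)$ we get $E_{jl}=u(\delta_{jl}-y_ju^{-1}u_l)$. The identity $\det(I-AB)=\det(I-BA)$ then gives
$${\det}_NE=({\det}_Nu)^n\,{\det}_N\bigl(1-u^{-1}(u-1)\bigr)=({\det}_Nu)^{n-1}.$$

A *cocycle* on a group is a map $\partial$ to a left module such that $\partial(gg')=\partial g+g\,\partial g'$.

**Proposition 5.** *Let $\Gamma\le\mathcal O$ be a subgroup all of whose elements have representatives with torsion pairs. Suppose that $g_*\in\Gamma$ has a torsion pair $(J_*^0,J_*^1)$, and that at some $\xi\in\Xi$*
$$\Delta_{J_*^0}(\xi)=0,\qquad d\Delta_{J_*^0}(\xi)\text{ is generic},\qquad\Delta_{J_*^1}(\xi)\ne0 .$$
*Then there is a cocycle $\partial:\Gamma\to\mathbb Z\Gamma$ with $\partial g_*=1$. It vanishes on every element that has a torsion pair with $\Delta_{J^0}(\xi)\Delta_{J^1}(\xi)\neq0$.*

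*Proof.* The constant term of $J_*^0(\xi)$ has corank one, because its determinant vanishes with nonzero differential. Row and column operations over the local ring $R$ therefore reduce $J_*^0(\xi)$ to $\operatorname{diag}(f,1,\dots,1)$. Taking $\det_1$ shows that $f=\ell+O(2)$, where $\ell$ is a nonzero multiple of that differential. So $\ell$ is generic.

For $g\in\Gamma$ put $p_{g,N}=\det_N(gf)$. Its lowest term is the irreducible polynomial $\det\ell$, so it is a prime of $\Lambda_N$ of order $N$. By Proposition 3, for $g\ne g'$ the primes $p_{g,N}$ and $p_{g',N}$ are non-associate for all large $N$.

Let $J$ be regular, and let $d<\infty$ be the order of vanishing of $\Delta_J$ at $\xi$. Restricting to diagonal matrices shows that $\det_NJ(\xi)$ has order at most $Nd$. It therefore has at most $d$ prime factors of order $N$, counted with multiplicity.

Fix a nonprincipal ultrafilter on $\mathbb N$. Let $v_g(J)$ be the limit along it of the multiplicity of $p_{g,N}$ in $\det_NJ(\xi)$. The sum of $v_g(J)$ over any finite subset of $\Gamma$ is at most $d$. Hence
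$$\operatorname{div}J=\sum_{g\in\Gamma}v_g(J)\,g$$
lies in $\mathbb Z\Gamma$. It is additive under $\oplus$. It also satisfies $\operatorname{div}(gJ)=g\operatorname{div}J$ whenever $g\in\mathcal A$ represents an element of $\Gamma$.

For such a $g$, with torsion pair $(J^0,J^1)$, set
$$\partial g=\operatorname{div}J^0-\operatorname{div}J^1.$$
If $(J'^0,J'^1)$ is another torsion pair for $g$, Lemma 4 applied to $J^0\oplus J'^1$ and $J'^0\oplus J^1$ shows that it gives the same value. By (a), $\partial$ is a cocycle. By (b), it vanishes on conjugations, so it descends to $\Gamma$.

Finally, $\operatorname{div}J_*^0=1$. If $\Delta_J(\xi)\neq0$, then $\det_NJ(\xi)$ is a unit, so $\operatorname{div}J=0$. ∎

We use the Almost Stability Theorem of Dicks and Dunwoody [DD, Theorem III.8.5] in the following form. *Let a group $\Gamma$ act on the functions $\Gamma\to\mathbb Z$ by left translation. Call two functions almost equal if they differ at finitely many points. Then every $\Gamma$-invariant almost equality class is the vertex set of a $\Gamma$-tree with finite edge stabilizers.*

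**Lemma 6.** *Let $\Gamma$ be a torsion-free group with elements $g_s$ and cocycles $\partial_s:\Gamma\to\mathbb Z\Gamma$ such that $\partial_sg_t=\delta_{st}$. Suppose that for each $g$, only finitely many $\partial_sg$ are nonzero. Then the $g_s$ are a basis of a free group $F$, and $F$ is a free factor of $\Gamma$.*

*Proof.* Suppose that $g_{s_1}^{\epsilon_1}\cdots g_{s_m}^{\epsilon_m}=1$, with $\epsilon_k=\pm1$, is a shortest nonempty reduced relation. Let $w_k$ be the product of the first $k-1$ letters if $\epsilon_k=1$, and of the first $k$ letters if $\epsilon_k=-1$. Applying $\partial_{s_1}$ gives
$$\sum_{k:\,s_k=s_1}\epsilon_kw_k=0 .$$
So there are $k<l$ with $s_k=s_l$, $\epsilon_k=-\epsilon_l$ and $w_k=w_l$. The subword strictly between positions $k$ and $l$ is then trivial in $\Gamma$. By minimality it is empty, which contradicts reducedness. Hence $F$ is free on the $g_s$.

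Now consider the cocycle
$$d(g)=g-1-\sum_s(\partial_sg)(g_s-1).$$
It vanishes on each $g_s$, hence on $F$. Conversely, if $d(g)=0$, projecting to $\mathbb Z[\Gamma/F]$ gives $gF=F$. So $d^{-1}(0)=F$.

Let $\varphi(x)$ be minus the coefficient of $x$ in $d(x)$. The coefficient of $gx$ in $d(gx)=d(g)+g\,d(x)$ shows that $d(g)=g\varphi-\varphi$ as functions on $\Gamma$. Thus the almost equality class of $\varphi$ is invariant, and the stabilizer of $\varphi$ is $F$. So $F$ is a vertex stabilizer of a $\Gamma$-tree whose edge stabilizers are finite, hence trivial. By Bass–Serre theory, $F$ is a free factor. ∎

## 4. The homomorphism $\Phi$

Let $(K,\rho,h)$ be a directed knot, and let $h'$ be the other half-axis. Let $\Sigma$ be the double cover of $S^3$ branched along $K$; the group $H_1(\Sigma)$ has odd order.

The covering involution $\sigma_K$ and the two lifts of $\rho$ are the nontrivial elements of a Klein four-group $V$. One lift, $\sigma_h$, has as fixed set the preimage of $h$. The other, $\sigma_{h'}$, has as fixed set the preimage of $h'$. This follows from the local model $\rho(z,t)=(\bar z,-t)$, $z=w^2$, in which the lifts are $(w,t)\mapsto(\pm\bar w,-t)$.

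The preimage $\Theta$ of $K\cup h\cup h'$ is a graph with two vertices $v_0,v_1$, lying over the initial and final points of $h$. It has six edges, which we orient from $v_0$ to $v_1$. Choose small invariant balls $B_\epsilon$ about $v_\epsilon$, and put
$$M=\Sigma\setminus(\Theta\cup\mathring B_0\cup\mathring B_1),\qquad\pi=\pi_1M .$$

Let $\sigma_h,\sigma_{h'},\sigma_K$ act on the sphere $S^2$ of imaginary unit quaternions by conjugation by $\mathbf i,\mathbf j,\mathbf k$ respectively. Put
$$(p_0,\dots,p_5)=(\mathbf i,-\mathbf i,\mathbf j,-\mathbf j,\mathbf k,-\mathbf k),\qquad P=S^2\setminus\{p_0,\dots,p_5\}.$$
Fix generators $x_j\in\pi_1P$ encircling the $p_j$ positively, with $x_0x_1\cdots x_5=1$. From now on $n=5$.

A *marking* is an equivariant diffeomorphism $\iota_\epsilon:S^2\to\partial B_\epsilon$ that preserves orientation for $\epsilon=0$ and reverses it for $\epsilon=1$. The thrice-punctured sphere $P/V$ has trivial pure mapping class group. Hence each marking is unique up to equivariant isotopy and the action of $V$.

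Call $\iota_0,\iota_1$ *compatible* if for every $j$ an edge joins $\iota_0(p_j)$ to $\iota_1(p_j)$. We denote that edge by $e_j$.

**Lemma 7.** *Each $\iota_0$ has a compatible $\iota_1$, unique up to equivariant isotopy.*

*Proof.* The group $V$ permutes the four pairs $(\pm\mathbf i,\pm\mathbf k)$ simply transitively. So exactly one choice of $\iota_1$ satisfies the condition for the edges over $h$ and $K$. We check that it also satisfies the condition over $h'$.

Let $\delta$ be the quarter circle from $\mathbf i$ to $\mathbf j$. Form a loop $a\subset S^3\setminus K$ from the parts of $h$ and $h'$ outside the balls and the projections of $\iota_0\delta$ and $\iota_1\delta$. The loop $\rho a$ is obtained by replacing $\delta$ with $\sigma_h\delta$.

The arcs $\delta$ and $\sigma_h\delta$ project to the two halves of a circle in $S^2/\sigma_K$ separating $\mathbf k$ from $-\mathbf k$. Thus $a-\rho a$ is the difference of two equally oriented meridians of one arc of $K$. So $\operatorname{lk}(\rho a,K)=\operatorname{lk}(a,K)$. Since $\rho$ reverses $K$, this number is zero. Therefore $a$ lifts to a closed loop in $\Sigma$, which is the required condition. ∎

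Thus $(M,\iota_0,\iota_1)$ is well defined up to diffeomorphism and isotopy. Join the two base points by a path. We get maps $\iota_0,\iota_1:\pi_1P\to\pi$ with
$$\iota_1(x_j)=\lambda_j\,\iota_0(x_j)\,\lambda_j^{-1},\tag{3}$$
where $\lambda_j$ follows the path and returns alongside $e_j$.

By Alexander duality, $H_2(M;\mathbb Q)=0$ and both markings induce isomorphisms on $H_1(\,\cdot\,;\mathbb Q)$. Stallings' theorem [St] says that a homomorphism of finitely generated groups which is bijective on rational $H_1$ and surjective on rational $H_2$ induces an isomorphism of Malcev completions.

We therefore get $\mu:\pi\to G$ with $\mu\iota_0(x_j)=x_j$. By (3), the formula $g_K(x_j)=\mu\iota_1(x_j)$ defines an element $g_K\in\mathcal A$. Its class $\Phi(K)\in\mathcal O$ does not depend on the path.

**Proposition 8.** *The map $\Phi$ induces a homomorphism $\widetilde{\mathcal C}\to\mathcal O$, and each $g_K$ has a torsion pair.*

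*Proof.* The manifold $M$ for $K\widetilde\#K'$ is obtained by gluing the end $\iota_1P$ for $K$ to the end $\iota_0P$ for $K'$. So $\Phi(K\widetilde\#K')=\Phi(K)\Phi(K')$. For the first claim it remains to show that $\Phi(K)=1$ when $K$ is trivial in $\widetilde{\mathcal C}$.

In that case $\rho$ extends to $B^4$, with fixed set a disc, and preserves a slice disc for $K$. These two discs meet in an arc. The double cover $W$ of $B^4$ branched along the slice disc is a rational homology ball with a $V$-action. The preimage $\mathcal B$ of the two discs consists of six discs, each bounded by one edge $e_j$ and a common arc from $v_0$ to $v_1$. In particular $\mathcal B$ is contractible.

With rational coefficients, duality gives $H_i(W,W\setminus\mathcal B)\cong H^{4-i}(\mathcal B,\Theta)$. Hence $H_2(W\setminus\mathcal B)=0$, and $H_1(W\setminus\mathcal B)$ is five-dimensional and generated by meridians. By Stallings' theorem, $M\to W\setminus\mathcal B$ induces an isomorphism of Malcev completions.

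The common arc has an equivariant product neighbourhood. Transporting $\iota_0$ along it gives a compatible marking, which is isotopic to $\iota_1$ by Lemma 7. So $\iota_0$ and $\iota_1$ are freely homotopic as maps $P\to W\setminus\mathcal B$. Therefore $\Phi(K)=1$.

For the second claim, note that $M$ is homotopy equivalent to a finite 2-complex of Euler characteristic $-4$. So $\pi$ has a presentation with generators $a_1,\dots,a_\nu$ and $\nu-5$ relators. Let $J^\epsilon$ be the image under $\mu$ of the square matrix of Fox derivatives of words representing $\iota_\epsilon(x_1),\dots,\iota_\epsilon(x_5)$, followed by the relators. Its augmentation presents the finite group $H_1(M)/\iota_\epsilon H_1(P)$. So $J^\epsilon$ is regular, and $J^\epsilon(0)$ is invertible over $R$.

Write $\mu(a_l)-1=\sum_jB_{lj}y_j$. The fundamental formula of Fox calculus gives
$$J^0(0)B=\begin{pmatrix}I\\0\end{pmatrix},\qquad J^1(0)B=\begin{pmatrix}E(g_K)\\0\end{pmatrix}.$$
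The last $\nu-5$ rows of $J^0$ and $J^1$ agree. Therefore
$$J^1(0)J^0(0)^{-1}=\begin{pmatrix}E(g_K)&*\\0&I\end{pmatrix},$$
and $(J^0,J^1)$ is a torsion pair. ∎

Fix such a pair for each $K$, and write $\Delta_K^\epsilon=\Delta_{J^\epsilon}$. Identify $\Xi$ with $H^1(M;\mathbb C)$ by evaluating on the meridians $x_j$. The constant term of $J^\epsilon(\xi)$ is a Fox matrix evaluated at the character $e^\xi$. This gives the following description.

> **(∗)** The kernel of the constant term of $J^\epsilon(\xi)$ is the space of cocycles $f:\pi\to\mathbb C$, for the action by the character $e^\xi$, that vanish on $\iota_\epsilon\pi_1P$.

A cocycle $f$ corresponds to the affine representation $\gamma\mapsto\bigl(z\mapsto e^{\xi(\gamma)}z+f(\gamma)\bigr)$.

## 5. Two-bridge knots

The circles $C=e_0-e_1$, $C'=e_2-e_3$ and $\widetilde K=e_4-e_5$ are the fixed sets of $\sigma_h$, $\sigma_{h'}$ and $\sigma_K$. Using the linking form of $\Sigma$, define the *type* of $K$ to be
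$$(r,r')=\bigl(\operatorname{lk}(C,C),\operatorname{lk}(C',C')\bigr)\in(\mathbb Q/\mathbb Z)^2 .$$
It has odd order, and $K^{-1}$ has type $-(r,r')$.

**Lemma 9.** *A directed 2-bridge knot is determined up to equivalence by its type. The type has one of the following forms, with reduced fractions and odd denominators greater than 1:*
$$\text{(I) }(q/p,\,0),\qquad\text{(II) }(0,\,q/p),\qquad\text{(III) }\pm(b/a,\,-a/b).$$
*In case (I), there is an orientation-preserving diffeomorphism of $(\Sigma,\Theta)$ that fixes $C$ pointwise, acts trivially on $H_1(\Sigma)$, and permutes $e_2,e_4,e_3,e_5$ cyclically. The same holds in case (II) with the roles of $C$ and $C'$ exchanged.*

*Proof.* Here $\Sigma$ is a lens space of odd order $p\geq3$. Every smooth finite group action on a spherical 3-manifold is smoothly conjugate to an isometric action [DL, Theorem E]. So we may write $\Sigma=S^3/\Pi$, with $S^3$ the unit quaternions and $v_0$ the image of $1$. We may also arrange that $\sigma_h,\sigma_{h'},\sigma_K$ are induced by conjugation by $\mathbf i,\mathbf j,\mathbf k$.

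The directed knot is then determined by $\Pi$. The circles $C,C',\widetilde K$ are the images of $e^{\mathbf i\mathbb R},e^{\mathbf j\mathbb R},e^{\mathbf k\mathbb R}$. Linking numbers in $\Sigma$ are $1/p$ times the linking numbers of the full preimages in $S^3$.

Lift $\Pi$ to the unique odd-order subgroup of $S^3\times S^3$ over it, where $(u,v)$ acts by $z\mapsto uzv^{-1}$. Let $(u,v)$ be a generator. Since $\Sigma/\sigma_K=S^3$, the involution $\sigma_K$ acts by $-1$ on $H_1(\Sigma)=\Pi$. So the imaginary parts of $u$ and $v$ are orthogonal to $\mathbf k$. Conjugation by $\mathbf i$ normalizes $\langle u\rangle$ and $\langle v\rangle$. Hence each of $u,v$ lies in $e^{\mathbf i\mathbb R}$ or in $e^{\mathbf j\mathbb R}$.

Suppose that both lie in $e^{\mathbf i\mathbb R}$. Write $z=z_1+z_2\mathbf j$. As $\Pi$ acts freely, it is generated by $(z_1,z_2)\mapsto(\zeta z_1,\zeta^qz_2)$, with $\zeta=e^{2\pi i/p}$ and $q$ prime to $p$. The invariant push-off $t\mapsto(\sqrt{1-\varepsilon^2}\,e^{it},\varepsilon e^{iqt})$ shows that $r=q/p$. The involution $\sigma_h$ acts trivially on $H_1(\Sigma)$ and reverses $C'$, so $[C']=0$ and $r'=0$. This is case (I). The required diffeomorphism is $(z_1,z_2)\mapsto(z_1,iz_2)$ or its inverse.

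If both lie in $e^{\mathbf j\mathbb R}$, we get case (II) in the same way.

Otherwise $u,v\ne1$ lie in different circles. Suppose first that $u\in e^{\mathbf i\mathbb R}$ and $v\in e^{\mathbf j\mathbb R}$. Conjugation by $\mathbf i$ gives $(u,v^{-1})\in\Pi$. So $\Pi=\langle u\rangle\times\langle v\rangle$, where the factors have coprime orders $a,b>1$. The preimage of $C$ consists of $b$ orbits of left multiplication by $e^{\mathbf i\mathbb R}$. Distinct orbits have linking number $+1$, so $r=b^2/ab=b/a$. The preimage of $C'$ consists of $a$ orbits of right multiplication by $e^{\mathbf j\mathbb R}$. These have linking number $-1$, so $r'=-a/b$. Exchanging left and right changes both signs. This is case (III).

In every case the type determines $\Pi$. ∎

Put
$$\xi^*=2\pi i\,(1,-1,1,-1,0,0)\in\Xi .$$
This class is $2\pi i$ times the rational linking number with $C+C'$. The character $\chi=e^{\xi^*}$ is trivial on meridians, so it factors through $H_1(\Sigma)$. Define
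$$\omega=\chi(e_4-e_0),\qquad\omega'=\chi(e_4-e_2).$$

The involution $\sigma_K$ acts by $-1$ on $H_1(\Sigma)$. It fixes $e_4$ and $e_5$, exchanges $e_0$ with $e_1$, and exchanges $e_2$ with $e_3$. Since $H_1(\Sigma)$ has odd order, it follows that $[\widetilde K]=0$ and
$$\bigl(\chi(e_4-e_j)\bigr)_{j=0}^5=(\omega,\omega^{-1},\omega',\omega'^{-1},1,1).\tag{4}$$
Also $\operatorname{lk}(C,C')=0$, because $\sigma_h$ preserves the linking form, fixes $C$ and reverses $C'$. Therefore
$$\omega^{-2}=\chi(C)=e^{2\pi ir},\qquad\omega'^{-2}=\chi(C')=e^{2\pi ir'}.$$
As $\omega$ and $\omega'$ have odd order, the pair $(\omega,\omega')$ and the type determine each other. Set
$$\ell_K=\omega X_0+\omega^{-1}X_1+\omega'X_2+\omega'^{-1}X_3+X_4+X_5 .$$

**Lemma 10.** *Let $K$ be a directed 2-bridge knot. Then $\Delta_K^0$ and $\Delta_K^1$ vanish at $\xi^*$. Their differentials there are nonzero multiples of $\ell_K$ and $\ell_{K^{-1}}$ respectively. The forms $\ell_K$ of inequivalent directed 2-bridge knots are not proportional.*

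*Proof.* By Lemma 9, the vector (4) has at least three distinct entries. In particular $\chi\neq1$ and $\ell_K\ne0$.

If two of the forms are proportional, their vectors (4) are related by a complex affine map. This map sends three points of the unit circle into the unit circle, so it is a rotation about $0$. It fixes $1$, so it is the identity. The types then agree, and Lemma 9 gives the last claim.

By (∗), the kernel at $\xi^*$ is the space of $\chi$-cocycles on the finite group $\pi_1\Sigma$. These are the multiples of $\chi-1$. So the constant term of $J^\epsilon(\xi^*)$ has corank one, and $\Delta_K^\epsilon(\xi^*)=0$.

Suppose that $\alpha\in\Xi$ lies in the kernel of $d\Delta_K^0(\xi^*)$. Work over $\mathbb C[t]/(t^2)$ with the character $e^{\xi^*+t\alpha}$. The Fox matrix has determinant zero, and it has corank one modulo $t$. So it has a kernel vector that is nonzero modulo $t$. This vector is a cocycle $f$ vanishing on $\iota_0\pi_1P$, and after scaling $f\equiv\chi-1\pmod t$.

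In the corresponding affine representation, $\iota_0(x_j)$ acts by $z\mapsto(1+t\alpha_j)z$. By (3), $\iota_1(x_j)$ acts by
$$z\mapsto z+t\alpha_j\bigl(z-f(\lambda_j)\bigr).$$
The product of these six maps is the identity. Since $\sum\alpha_j=0$, this gives $\sum\alpha_j\chi(\lambda_j)=0$. Now $\lambda_j-\lambda_4$ is homologous in $\Sigma$ to $e_4-e_j$, so this equation says $\ell_K(\alpha)=0$.

Thus $\ker d\Delta_K^0(\xi^*)\subseteq\ker\ell_K$, which proves the claim for $\Delta_K^0$. Exchanging the two ends replaces $\lambda_j$ by $\lambda_j^{-1}$. This inverts the entries of (4) and proves the claim for $\Delta_K^1$. ∎

We use two classical facts about an oriented link $L\subset S^3$.

- **(L1)** Let $\tau\ne0,1$ lie in a field of characteristic zero, and let every meridian act on that field by $\tau$. The twisted $H^1$ of $S^3\setminus L$ is nonzero if and only if $\tau$ is a root of the one-variable Alexander polynomial of $L$.
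- **(L2)** [H] If $L$ has $p$ components, the coefficient of $z^{p-1}$ in $\nabla_L$ is $\pm\sum_T\prod_{ij\in T}\operatorname{lk}(L_i,L_j)$. The sum runs over all trees $T$ with vertex set $\{1,\dots,p\}$.

By Lemma 10, the zero set of $\Delta_K^0$ is a smooth complex hypersurface near $\xi^*$. Let $Z_K$ be a sufficiently small connected neighbourhood of $\xi^*$ in it. Call a subset of $Z_K$ *thin* if it lies in a countable union of proper analytic subsets.

**Lemma 11.** *For a directed 2-bridge knot $K$, the form $d\Delta_K^0(\xi)$ is generic for all $\xi\in Z_K$ outside a thin set.*

*Proof.* Write $d\Delta_K^0(\xi)=\sum c_j(\xi)X_j$. Case (II) is symmetric to case (I), so consider cases (I) and (III), and take the indices $0,1$ as the distinguished pair in (1).

At $\xi^*$, the values $c_0$ and $c_1$ differ from each other and from all the other $c_j$. So the $\kappa_{ij}$ are holomorphic on $Z_K$, and $\kappa_{ij}=1$ exactly where $c_i=c_j$. It suffices to show that no $\kappa_{ij}$ is a rational constant.

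*Case (III).* The orders of $\omega$ and $\omega'$ are coprime. Hence some Galois automorphism inverts $\omega$ and fixes $\omega'$. It inverts $\kappa_{ij}(\xi^*)$, so a rational value of $\kappa_{ij}(\xi^*)$ must be $\pm1$. In terms of the vector (4), the value $-1$ means
$$2(c_ic_j+1)=(c_i+c_j)(\omega+\omega^{-1}).$$
This is impossible for $\{c_i,c_j\}=\{\omega',\omega'^{-1}\}$ or $\{\omega'^{\pm1},1\}$, because $|\omega+\omega^{-1}|<2$ and $\omega'\ne-1$. So only the pair $\{4,5\}$ remains, and we must show that $c_4\not\equiv c_5$ on $Z_K$.

*Case (I).* Every $\kappa_{ij}(\xi^*)$ equals $1$. So we must show that $c_i\not\equiv c_j$ for distinct $i,j\in\{2,3,4,5\}$. By (∗) and the diffeomorphism in Lemma 9, the set $\{\alpha:\Delta_K^0(\xi^*+\alpha)=0\}$ is invariant under the cyclic permutation $(2\,4\,3\,5)$ of coordinates. Hence the equivalence relation $c_i\equiv c_j$ is invariant under this 4-cycle. Any nontrivial invariant equivalence relation identifies $4$ with $5$. So again it suffices to show that $c_4\not\equiv c_5$.

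Suppose then, in either case, that $c_4\equiv c_5$ on $Z_K$. The constant vector field $\beta=(0,0,0,0,1,-1)$ is then tangent to $Z_K$. So $\Delta_K^0(\xi^*+t\beta)=0$ for all small $t$.

For small $t\neq0$, (∗) gives a nonzero cocycle vanishing on $\iota_0\pi_1P$. Its affine representation kills the meridians $x_0,\dots,x_3$, so the cocycle descends to $\pi_1(\Sigma\setminus\widetilde K)$. It is not a coboundary, since it is nonzero and vanishes on $x_4$, which acts by $e^t\ne1$.

Let $L\subset S^3$ be the preimage of $\widetilde K$ in the universal cover of $\Sigma$, with the lifted orientation. Restriction to a subgroup of finite index is injective on $H^1$ in characteristic zero. By (L1), $e^t$ is a root of the Alexander polynomial of $L$ for all small $t\ne0$. Thus $\nabla_L=0$.

On the other hand $[\widetilde K]=0$, so $L$ has $p$ components. They are disjoint great circles, so their pairwise linking numbers are $\pm1$. By (L2), the coefficient of $z^{p-1}$ in $\nabla_L$ is congruent modulo 2 to the number of trees, $p^{p-2}$. This number is odd, a contradiction. ∎

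## 6. Proofs of the main results

**Proof of Theorem A.** Let $\Gamma=\Phi(\widetilde{\mathcal C})\le\mathcal O$. It is torsion-free by Lemma 1, and its elements have torsion pairs by Proposition 8.

By Lemma 10, the hypersurfaces $Z_s$, for $s\in\mathcal S$, all pass through $\xi^*$ and have distinct tangent hyperplanes there. Moreover:

1. For any directed knot $K$, the function $\Delta_K^0\Delta_K^1$ vanishes identically on only finitely many $Z_s$. This is because its germ at $\xi^*$ is nonzero, and so has finitely many irreducible factors.
2. For $s,t\in\mathcal S$, the function $\Delta_t^\epsilon$ vanishes identically on $Z_s$ only if $t=s$ and $\epsilon=0$. This is because its differential at $\xi^*$ would be proportional to $\ell_s$, and $\mathcal S$ contains no inverse pair.

There are countably many directed knots up to equivalence. By Lemma 11 and Baire's theorem, we can choose $\xi_s\in Z_s$ with two properties: the form $d\Delta_s^0(\xi_s)$ is generic, and $\Delta_K^\epsilon(\xi_s)\ne0$ whenever $\Delta_K^\epsilon$ does not vanish identically on $Z_s$.

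Proposition 5, applied to $\Phi(s)$ at $\xi_s$, gives a cocycle $\partial_s:\Gamma\to\mathbb Z\Gamma$. By statement 2, $\partial_s\Phi(t)=\delta_{st}$. By statement 1, for each $K$ only finitely many $\partial_s\Phi(K)$ are nonzero. Lemma 6 now gives $\Gamma=F*H$, with $F$ free on the elements $\Phi(s)$. ∎

**Proof of Corollary B.** The homomorphism $F\to\widetilde{\mathcal C}$, $s\mapsto[s]$, has a left inverse, namely $\Phi$ followed by the projection $F*H\to F$. All three statements follow. ∎

**Proof of Theorem C.** Suppose that $\Phi(K)=1$. We show that $\nabla_{\widehat{L_b}(K)}=0$.

The complement of a neighbourhood of $h$ in $S^3$ is a cylinder $D^2\times I$, in which $K$ is a 2-string link. Choose the product structure so that the strings have linking number zero. The closure of this string link is the butterfly link.

Let $M'$ be the complement of the strings, and let $x,y$ be the standard generators of the fundamental group of the twice-punctured disc. Let $G'$ be the Malcev completion of $\langle x,y\rangle$. Join the base points by a vertical path in $\partial D^2\times I$. As in Section 4, we obtain $\mu':\pi_1M'\to G'$ and an automorphism $g'$ of $G'$ comparing the two ends.

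The branched covering induces a map $\pi_1P\to\langle x,y\rangle$ whose image has index two, and hence a surjection $G\to G'$. The two ends of $M'$ are thrice-punctured spheres, so their markings agree up to isotopy with those induced by $\iota_0,\iota_1$. The surjection therefore intertwines $g_K$ and $g'$, up to a conjugation. Since $\Phi(K)=1$, the automorphism $g'$ is conjugation by some $e^w\in G'$.

Now $g'(xy)=xy$, so $w$ commutes with $\log(xy)$. This element belongs to a free generating set of the completed Lie algebra, so $w$ is a scalar multiple of it. The linking number is zero, so $g'$ conjugates $x$ and $y$ by null-homologous longitudes. Thus $g'$ is the identity modulo terms of degree 3, which forces $w=0$.

So $g'$ is the identity. The group of the closure is obtained from $\pi_1M'$ by identifying the two ends, so $\mu'$ factors through it. Compose with the representation of $G'$ over $\mathbb C[[t]]$ given by
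$$\log x\mapsto t\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad\log y\mapsto-t\begin{pmatrix}1&1\\0&0\end{pmatrix}.$$
The result is a nonabelian affine representation of the link group. In it, the oriented meridians $x,y^{-1}$ of $\widehat{L_b}(K)$ have linear part $e^t$. Its cocycle is not a coboundary, since the representation is nonabelian. By (L1) over $\mathbb C((t))$, the element $e^t$ is a root of the Alexander polynomial of $\widehat{L_b}(K)$. As $e^t$ is transcendental over $\mathbb C$, we conclude that $\nabla_{\widehat{L_b}(K)}=0$.

For the second statement, suppose that $\Phi(K)\neq1$. Then $\Phi(K)$ has infinite order. It lies in $F(\mathcal S_0)*H$ for some finite $\mathcal S_0\subset\mathcal S$. Hence $\Phi(K)$ and the elements of $\mathcal S\setminus\mathcal S_0$ satisfy no nontrivial relation in $F*H$. The corresponding knots therefore satisfy none in $\widetilde{\mathcal C}$. ∎
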